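\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Rational manifolds without positive K\"{a}hler scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the moment polyhedra of torus invariant K\"{a}hler geometry to build projective manifolds on which a curvature condition fails in all K\"{a}hler classes at once.

In every dimension $n\geq 3$ we construct

(i) a rational manifold on which every K\"{a}hler metric has negative total scalar curvature, so that uniruledness does not characterize positive K\"{a}hler scalar curvature, and rational connectedness does not characterize positive K\"{a}hler holomorphic sectional curvature;

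(ii) a toric manifold with no extremal K\"{a}hler metric in any class.

Neither exists in dimension two.
\end{abstract}

\tableofcontents

\newpage

Positive curvature forces a K\"{a}hler manifold to contain rational curves. Yau \cite{Y1} showed that the plurigenera vanish if some K\"{a}hler metric has positive total scalar curvature. Heier and Wong \cite{HW} showed that a projective manifold with such a metric is uniruled. It is natural to expect the converse: \textit{every uniruled projective manifold should carry a K\"{a}hler metric of positive scalar curvature}, or at least one of positive total scalar curvature (see \cite{HW}, \cite{CRS}).

There is good evidence for this. It holds for surfaces, by work which begins with Yau \cite{Y1} and Hitchin \cite{Hi} and was completed by Brown \cite{Br}. On a toric manifold every K\"{a}hler class contains a metric of positive scalar curvature \cite{Sh}. On an arbitrary uniruled projective manifold there is a balanced metric of positive total scalar curvature \cite{CRS} and a Hermitian metric of positive Chern scalar curvature \cite{Ya2}. The K\"{a}hler question in dimension three and higher has, to our knowledge, remained open.

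There is a parallel question for holomorphic sectional curvature, whose relation to rationality appears in Yau's problem list \cite{Y2}. A compact K\"{a}hler manifold of positive holomorphic sectional curvature is rationally connected \cite{Ya1}, and one asks whether every rationally connected manifold, or at least every rational one, has such a K\"{a}hler metric.

Calabi's extremal metrics lead to a question of the same type. Some complex manifolds have no extremal metric at all \cite{Lv}, but for toric manifolds the known obstructions concern particular classes \cite{Do}, \cite{HSY}. Every toric surface \cite{WZ} and every Bott manifold \cite{BCT} has an extremal metric in some class. Is this true for every projective toric manifold?

We answer these three questions in the negative, in every dimension $n\geq 3$:

(1) There is a smooth projective rational $n$-fold $X$ with $c_{1}(X)\cdot \alpha ^{n-1}<0$ for every K\"{a}hler class $\alpha $ (Theorem \ref{Main}). When $n=3$, it differs by a single Atiyah flop from a threefold which has K\"{a}hler classes of positive total scalar curvature;

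(2) No K\"{a}hler metric on $X$ has nonnegative scalar curvature, or nonnegative holomorphic sectional curvature (Corollary \ref{Curv});

(3) There is a smooth projective toric $n$-fold with no extremal K\"{a}hler metric (Theorem \ref{Extremal}).

\bigskip

It is easy to find one bad K\"{a}hler class. The difficulty is to exclude all the good ones, and for this we need to see the whole K\"{a}hler cone at once. We use moment polyhedra. This resembles the point of view of Leung \cite{Le}, who studies a $T^{n}$-invariant K\"{a}hler manifold through the Legendre transformation on the base and the Fourier transformation on the fibers. He observes that varying the symplectic structure, with the complex structure fixed, amounts to varying the Legendre dual coordinates. After compactification these coordinates fill out a polyhedron. The complex structure fixes the normals of this polyhedron and decides which facets meet, and the K\"{a}hler class is free to move the facets in parallel.

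We choose the incidences so that they impose a cyclic chain of inequalities which only just has a solution. Then \textit{every} K\"{a}hler class gives nearly the same polyhedron, and we can make that polyhedron a bad one.

Cyclic chains with no solution are the classical source of complete nonprojective toric threefolds \cite{Od}. Fujino and Payne \cite{FP} and Fujino and Sato \cite{FS} used related fans to obtain unusual nef cones. We borrow this device, but stay on the projective side of it. The manifold in (1) has an action of a torus of dimension $n-1$, and our description of its line bundles is a case of the divisorial polytopes of Ilten and S\"{u}ss \cite{IS}. The obstruction used in (3) is Donaldson's \cite{Do}.

\section{$T^{n}$-invariant K\"{a}hler classes and their polyhedra}

In this section we fix notation and recall the standard facts that we need. References are \cite{CLS} and \cite{Gu}.

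\bigskip

\textbf{Legendre transformation}

A $T^{n}$-invariant K\"{a}hler metric on a toric manifold is given on the open orbit $\mathbb{R}^{n}\times iT^{n}$ by a convex function $\phi $ on $\mathbb{R}^{n}$. The gradient of $\phi $ is the moment map, and the Legendre transform $\psi $ of $\phi $ is defined on its image. This image depends, up to translation, only on the K\"{a}hler class.

To describe it, let $\Sigma $ be the fan, which is smooth. Its support will be either $\mathbb{R}^{n}$ or a half space. In the second case the manifold is proper over $\mathbb{C}$, and ample means relatively ample. Let $\nu $ run over the primitive generators of the rays, and let $D_{\nu }$ be the corresponding divisors. To a real divisor $L=\sum h_{\nu }D_{\nu }$ we associate
\begin{equation*}
P_{L}=\left\{ x\in \mathbb{R}^{n}:\left\langle \nu ,x\right\rangle +h_{\nu }\geq 0\text{ for all }\nu \right\} .
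\end{equation*}
Linear equivalence translates $P_{L}$. The divisor $L$ is ample if and only if it is positive on all compact invariant curves, and if and only if $\Sigma $ is the normal fan of $P_{L}$. The vertices of $P_{L}$ depend linearly on $L$ in the closure of the ample cone. In the compact case the K\"{a}hler classes are the ample real classes, and $P_{L}$ is the moment polytope.

On the facet $P_{\nu }$ with normal $\nu $ we use the measure $\sigma $ which is Euclidean area divided by $\left| \nu \right| $. If $L$ is ample and $P_{\nu }$ is compact, then
\begin{equation}
L^{n-1}\cdot D_{\nu }=\left( n-1\right) !\,\sigma \left( P_{\nu }\right) .  \label{facet}
\end{equation}

\bigskip

\textbf{Fourier modes}

Let $L$ be an ample integral divisor. The Fourier decomposition along the torus fibers gives a basis of sections of $kL$, namely the characters $\chi ^{x}$ with $x\in kP_{L}\cap \mathbb{Z}^{n}$. In the same way the sections of $kL$ on $D_{\nu }$ have a basis indexed by the lattice points of $kP_{\nu }$.

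\bigskip

\textbf{Faces which survive a resolution}

Our polyhedra will at first define singular varieties. A cone is called smooth if it is generated by part of a basis of the lattice.

\begin{lemma}
\label{Survive}Let $P$ be a rational polyhedron of dimension $n$ with a vertex. Its normal fan has a smooth refinement $\Sigma $ which contains all of its smooth cones and carries an ample divisor. If $\tau $ is one of these smooth cones and $L=\sum h_{\nu }D_{\nu }$ is any ample divisor for $\Sigma $, then there is a point of $P_{L}$ at which $\left\langle \nu ,x\right\rangle +h_{\nu }=0$ for all generators $\nu $ of $\tau $.
\end{lemma}

Proof of lemma: The first statement is toric resolution of singularities by a projective morphism \cite[Theorem 11.1.9]{CLS}. The second holds because $\tau $ is a cone in the normal fan of $P_{L}$. $\square $

\section{A fiber which is multiple in every K\"{a}hler class}

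From now on $n=d+1$ with $d\geq 2$. We construct a degeneration of $\mathbb{P}^{d}$ in which the nonreduced components carry at least half of the volume of the central fiber, whichever ample class is used.

\bigskip

\textbf{Toric degenerations of }$\mathbb{P}^{d}$

Let $x_{1},...,x_{d}$ be coordinates on $\mathbb{R}^{d}$ and put $x_{0}=1-x_{1}-\cdots -x_{d}$. We write
\begin{equation*}
\Delta _{\eta }=\left\{ x_{j}\geq \eta \text{ for }j=0,...,d\right\} ,\qquad \Delta =\Delta _{0}.
\end{equation*}
Let $o_{j}$ be the vertex of $\Delta $ where $x_{j}=1$, so $o_{0}$ is the origin. The gradients $\rho _{j}$ of the functions $x_{j}$ generate the fan of $\mathbb{P}^{d}$. We regard them as vectors in $\mathbb{R}^{d}\times \left\{ 0\right\} $.

\begin{definition}
A model is a toric manifold $Y$ with an ample divisor, whose fan has support $\mathbb{R}^{d}\times \mathbb{R}_{\geq 0}$ and restricts on $\mathbb{R}^{d}\times \left\{ 0\right\} $ to the fan of $\mathbb{P}^{d}$.
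\end{definition}

The last coordinate defines a projective morphism $Y\rightarrow \mathbb{C}$, and the part over $\mathbb{C}^{\ast }$ is $\mathbb{P}^{d}\times \mathbb{C}^{\ast }$. The generators other than the $\rho _{j}$ have the form $u=\left( p_{u},m_{u}\right) $ with $m_{u}\geq 1$. We call them vertical. The central fiber is $\sum m_{u}D_{u}$.

If $L$ is ample, of degree $s$ on the general fiber, then after a translation
\begin{equation*}
P_{L}=\left\{ \left( x,y\right) :x\in s\Delta ,\ y\geq -\Psi \left( x\right) \right\} ,\qquad \Psi \left( x\right) =\min_{u}\frac{\left\langle p_{u},x\right\rangle +h_{u}}{m_{u}}.
\end{equation*}
The function $\Psi $ is concave. Let $C_{u}\subset s\Delta $ be the cell where the minimum is attained by $u$. By (\ref{facet}),
\begin{equation}
L^{d}\cdot D_{u}=d!\,\mathrm{vol}\left( C_{u}\right) /m_{u}.  \label{cell}
\end{equation}
Notice that $m_{u}\geq 2$ whenever the gradient of $\Psi $ on $C_{u}$ is not integral.

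\bigskip

\textbf{Twisting at the vertices}

\begin{proposition}
\label{Fiber}For every $N\geq 1$ there is a model $Y$ with the following properties.

(i) Its fan contains the cone generated by $\rho _{1},...,\rho _{d}$ and $\left( 0,1\right) $.

(ii) There is an ample rational divisor with $s=1$ and $\Psi \left( o_{j}\right) -\Psi \left( o_{0}\right) >-1/N$ for $j=1,...,d$.

(iii) Every ample divisor $L$ satisfies
\begin{equation*}
\sum_{u}\left( m_{u}-1\right) L^{d}\cdot D_{u}\geq \frac{s^{d}}{4}.
\end{equation*}
\end{proposition}

Proof of proposition: Indices are taken modulo $d+1$. We choose four constants in turn. Take $0<\eta <1$ so that $\Delta _{2\eta }$ has at least half of the volume of $\Delta $. Take a positive integer $R$ so large that the convex hull of any points
\begin{equation}
y_{a}=\theta _{a}o_{a}+\left( 1-\theta _{a}\right) o_{a+1},\qquad 0\leq \theta _{a}\leq \frac{d+1}{R+2},\qquad a=0,...,d,  \label{near}
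\end{equation}
contains $\Delta _{\eta }$. Take an integer $K>\left( R+1\right) /\eta $, and finally a prime $m>2NK$. Define
\begin{equation*}
\lambda _{a}=-K\left( x_{1}+\cdots +x_{d}\right) +Rx_{a}-x_{a+1},\qquad u_{a}=\left( \nabla \lambda _{a},m\right) .
\end{equation*}
At the vertex $o_{a+1}$ the smallest of these functions is $\lambda _{a}$, and no other attains the same value. This value is $-1$ at $o_{0}$ and $-K-1$ at the other vertices. For a small rational $\gamma >0$ put
\begin{equation*}
\Psi ^{0}=\frac{1}{m}\min \left\{ \lambda _{0},...,\lambda _{d},-1-\gamma \right\} ,\qquad P^{0}=\left\{ x\in \Delta ,\ y\geq -\Psi ^{0}\left( x\right) \right\} .
\end{equation*}

At $o_{0}$ the constant is the strict minimum, so the normal fan of $P^{0}$ contains the smooth cone in (i). Next consider the open edge from $o_{a+1}$ to $o_{a}$. Near $o_{a+1}$ it contains a point where $\lambda _{a}<-1$ and $\lambda _{a}$ is smaller than all other $\lambda _{b}$. For $a=d$ this uses $K>R+1$. So when $\gamma $ is small the normal fan contains the cones
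\begin{equation*}
\tau _{a}=\mathrm{cone}\left( u_{a},\ \rho _{k}\text{ for }k\neq a,a+1\right) .
\end{equation*}
These cones are smooth. Indeed the $\rho _{k}$ in question are part of a basis, and in the quotient by them $u_{a}$ becomes
\begin{equation*}
\left( \lambda _{a}\left( o_{a}\right) -\lambda _{a}\left( o_{a+1}\right) ,\ m\right) \in \mathbb{Z}^{2}.
\end{equation*}
The first entry is $R+1$ or $R+1\pm K$. It is nonzero and smaller than the prime $m$ in absolute value, so the vector is primitive.

Let $Y$ be given by Lemma \ref{Survive}. The cones in $\mathbb{R}^{d}\times \left\{ 0\right\} $ are smooth and therefore unchanged, so $Y$ is a model and satisfies (i). The polyhedron $P^{0}$ defines a divisor in the closure of the ample cone of $Y$, and
\begin{equation*}
\Psi ^{0}\left( o_{j}\right) -\Psi ^{0}\left( o_{0}\right) =\frac{-K+\gamma }{m}>-\frac{1}{2N}.
\end{equation*}
A nearby ample divisor gives (ii).

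Now let $L$ be any ample divisor. We scale it so that $s=1$, and consider the concave function
\begin{equation*}
g=m\Psi +K\left( x_{1}+\cdots +x_{d}\right) .
\end{equation*}
The generators $u_{a}$ give constants $c_{a}$ such that
\begin{equation}
g\leq Rx_{a}-x_{a+1}+c_{a}\quad \text{on }\Delta .  \label{upper}
\end{equation}
By Lemma \ref{Survive} applied to $\tau _{a}$, equality holds at some point $y_{a}=\theta _{a}o_{a}+\left( 1-\theta _{a}\right) o_{a+1}$ with $0\leq \theta _{a}\leq 1$. Since $d\geq 2$, the coordinate $x_{a-1}$ vanishes at $y_{a}$. So (\ref{upper}) for the index $a-1$ gives
\begin{equation*}
R\theta _{a}-\left( 1-\theta _{a}\right) +c_{a}\leq -\theta _{a}+c_{a-1},
\end{equation*}
that is,
\begin{equation}
\left( R+2\right) \theta _{a}\leq 1+c_{a-1}-c_{a}.  \label{chain}
\end{equation}
When we add these inequalities the constants $c_{a}$ cancel. Hence the points $y_{a}$ satisfy (\ref{near}), and their convex hull contains $\Delta _{\eta }$.

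Put $c=\min c_{a}$. We have $g\left( y_{a}\right) \geq c-1$ for all $a$, and $g\leq c+R$ by (\ref{upper}). By concavity
\begin{equation*}
c-1\leq g\leq c+R\quad \text{on }\Delta _{\eta }.
\end{equation*}
From a point of $\Delta _{2\eta }$ we can move by $\pm \eta $ in the $x_{1}$ direction and stay in $\Delta _{\eta }$. Using concavity again, $\left| \partial g/\partial x_{1}\right| \leq \left( R+1\right) /\eta <K$ almost everywhere on $\Delta _{2\eta }$. Therefore
\begin{equation*}
-1<-\frac{2K}{m}<\frac{\partial \Psi }{\partial x_{1}}<0
\end{equation*}
there. So the cells with $m_{u}\geq 2$ cover $\Delta _{2\eta }$, and (\ref{cell}) gives
\begin{equation*}
\sum_{u}\left( m_{u}-1\right) L^{d}\cdot D_{u}=d!\sum_{u}\left( 1-\frac{1}{m_{u}}\right) \mathrm{vol}\left( C_{u}\right) \geq \frac{d!}{2}\mathrm{vol}\left( \Delta _{2\eta }\right) \geq \frac{1}{4}.
\end{equation*}
This proves (iii). $\square $

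\bigskip

Remark: For $d=1$ the indices $a-1$ and $a+1$ coincide and (\ref{chain}) is lost. This is where the construction needs $n\geq 3$.

\section{Rational manifolds of negative total scalar curvature}

We insert many copies of the above fiber into a $\mathbb{P}^{d}$-bundle over $\mathbb{P}^{1}$. The base then behaves like a curve of high genus. This is not enough, because one can make the base very large and its curvature very small. We prevent that by a flip along a section.

\bigskip

\textbf{Gluing the fibers}

Put
\begin{equation*}
N=4\left( d^{2}+d+3\right) .
\end{equation*}
Let $Y_{1},...,Y_{N}$ be copies of the model in Proposition \ref{Fiber}. Let $Y_{0}$ be the model whose only vertical generator is $\left( \mathbf{1},1\right) $, where $\mathbf{1}=\left( 1,...,1\right) $.

Choose distinct points $z_{0},...,z_{N}\in \mathbb{P}^{1}$ and let $U$ be their complement. A rational function of degree one with its zero at $z_{i}$ and its pole at another $z_{j}$ embeds $U_{i}=U\cup \left\{ z_{i}\right\} $ in $\mathbb{C}$. We restrict $Y_{i}$ to $U_{i}$ and glue these pieces along $\mathbb{P}^{d}\times U$. The result is a smooth rational variety with a proper morphism
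\begin{equation*}
\pi :X^{\prime }\rightarrow \mathbb{P}^{1}.
\end{equation*}
The torus $T=\left( \mathbb{C}^{\ast }\right) ^{d}$ acts along the fibers. We write $F$ for the class of a fiber, $D_{0},...,D_{d}$ for the divisors given by $\rho _{0},...,\rho _{d}$, and $D_{u}$ for the components of the $N+1$ special fibers.

The complement of these divisors is $T\times U$, which has trivial Picard group. So every divisor class is a combination $L$ of them. If $L$ is relatively ample, of degree $s$ on the general fiber, we normalize it by a character of $T$ so that its horizontal part is $sD_{0}$. It then determines concave functions $\Psi _{0},...,\Psi _{N}$ on $s\Delta $, one for each special fiber. Conversely, ample divisors on the $Y_{i}$ with the same $s$ glue to a relatively ample divisor. In particular $X^{\prime }$ is projective. We put
\begin{equation*}
h=\Psi _{0}+\Psi _{1}+\cdots +\Psi _{N}.
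\end{equation*}
Here $\Psi _{0}\left( x\right) =\Psi _{0}\left( 0\right) +x_{1}+\cdots +x_{d}$. For $i\geq 1$, property (i) says that the constant function $\Psi _{i}\left( 0\right) $ occurs in the minimum defining $\Psi _{i}$. Hence
\begin{equation}
h\left( x\right) \leq h\left( 0\right) +x_{1}+\cdots +x_{d}\leq h\left( 0\right) +s.  \label{height}
\end{equation}

The fixed points of $T$ in the general fiber sweep out the sections $S_{j}=\bigcap_{k\neq j}D_{k}$. Each of them meets just one component of each special fiber, transversally, and this component has multiplicity one. If we add the divisor of $\chi ^{so_{j}}$ to $L$, the coefficients of the $D_{k}$ with $k\neq j$ become zero, and the coefficient of that component over $z_{i}$ becomes $\Psi _{i}\left( so_{j}\right) $. Therefore
\begin{equation}
L\cdot S_{j}=h\left( so_{j}\right) .  \label{section}
\end{equation}
The section $S_{0}$ meets the component $\left( \mathbf{1},1\right) $ over $z_{0}$, and the component $\left( 0,1\right) $ over each other $z_{i}$. Intersecting it with the divisor of the $k$-th coordinate of $T$ gives $D_{k}\cdot S_{0}+1=0$ for $k=1,...,d$. So its normal bundle is $\mathcal{O}\left( -1\right) ^{\oplus d}$.

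On a toric manifold the invariant volume form has a simple pole along each invariant divisor. It follows that $K_{X^{\prime }}+\sum D_{j}+\sum D_{u}$ is the pullback of $K_{\mathbb{P}^{1}}+\sum z_{i}$. That is
\begin{equation}
-K_{X^{\prime }}=\sum_{j=0}^{d}D_{j}+2F-\sum_{u}\left( m_{u}-1\right) D_{u}.  \label{canonical}
\end{equation}

\bigskip

\textbf{Flipping a section}

Let $q:\tilde{X}\rightarrow X^{\prime }$ be the blowup of $S_{0}$. The exceptional divisor is $E=\mathbb{P}^{1}\times \mathbb{P}^{d-1}$, with normal bundle $\mathcal{O}\left( -1,-1\right) $. Let $e$ be the class of $\mathbb{P}^{1}\times \left\{ pt\right\} $ and $e^{\prime }$ the class of a line in $\left\{ pt\right\} \times \mathbb{P}^{d-1}$. We continue to write $F$ for its pullback. Then
\begin{equation*}
E\cdot e=E\cdot e^{\prime }=-1,\qquad F\cdot e=1,\qquad F\cdot e^{\prime }=0,\qquad K_{\tilde{X}}\cdot e=-1.
\end{equation*}

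\begin{lemma}
There is a smooth projective variety $X$ and a morphism $p:\tilde{X}\rightarrow X$ which contracts $E$ onto $\mathbb{P}^{d-1}$ and is the blowup of this submanifold.
\end{lemma}

Proof of lemma: On $Y_{1},...,Y_{N}$ take the divisor in Proposition \ref{Fiber}(ii), and choose the constant in $\Psi _{0}$ so that $h\left( 0\right) =0$. By (\ref{section}) the resulting relatively ample divisor $L$ satisfies
\begin{equation*}
L\cdot S_{0}=0,\qquad L\cdot S_{j}>1-N\cdot \frac{1}{N}=0\quad \text{for }j\geq 1.
\end{equation*}
An irreducible $T$-invariant curve in $X^{\prime }$ either lies in a fiber or is one of the $S_{j}$. So $L$ is positive on all such curves except $S_{0}$.

By the Borel fixed point theorem on the Chow variety, every curve in $\tilde{X}$ is numerically equivalent to an effective combination of $T$-invariant curves. The curves in $E$ are nonnegative combinations of $e$ and $e^{\prime }$. The invariant curves not contained in $E$ lie in finitely many numerical classes, and $q^{\ast }L$ is positive on them. So the cone of curves is finitely generated. For small $\varepsilon >0$, the class
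\begin{equation*}
H=q^{\ast }L-\varepsilon \left( E+F\right)
\end{equation*}
vanishes on $e$ and is positive on the other generators. Thus $e$ spans an extremal ray, on which $K_{\tilde{X}}$ is negative.

The contraction theorem \cite[Theorem 3.7]{KM} gives a morphism $p$ with connected fibers onto a normal projective variety $X$, which contracts exactly the curves in this ray. Such a curve has negative intersection with $E$, so it lies in $E$ and is of the form $\mathbb{P}^{1}\times \left\{ pt\right\} $. Since $E\cdot e=-1$, the criterion of Fujiki and Nakano \cite{FN} says that these curves can be blown down to give a complex manifold. That manifold is $X$, because $X$ is normal and the two maps have the same fibers. $\square $

\bigskip

\textbf{Computing the total scalar curvature}

Let $\alpha $ be an ample rational class on $X$. We write
\begin{equation*}
\beta =p^{\ast }\alpha =q^{\ast }L-rE,
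\end{equation*}
where $L$ is a rational class on $X^{\prime }$. Then $r=\beta \cdot e^{\prime }>0$, and $\beta \cdot e=0$ gives $L\cdot S_{0}=-r$. If $C$ is a curve in a fiber of $\pi $ and $\tilde{C}$ is its strict transform, then
\begin{equation*}
L\cdot C=\beta \cdot \tilde{C}+rE\cdot \tilde{C}>0.
\end{equation*}
So $L$ is relatively ample and the previous discussion applies to it. By (\ref{section}) we have $h\left( 0\right) =-r<0$. Now (\ref{height}) gives the estimate for which the flip was made:
\begin{equation}
h\leq s\quad \text{on }s\Delta .  \label{small}
\end{equation}

Let $\tilde{D}_{j}$ be the strict transform of $D_{j}$. Exactly $d$ of the $D_{j}$ contain $S_{0}$, and $K_{\tilde{X}}=q^{\ast }K_{X^{\prime }}+\left( d-1\right) E$. Also $K_{\tilde{X}}=p^{\ast }K_{X}+E$. The restriction of $\beta $ to $E$ is pulled back from $\mathbb{P}^{d-1}$, so $\beta ^{d}\cdot E=0$. Therefore (\ref{canonical}) gives
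\begin{equation}
c_{1}\left( X\right) \cdot \alpha ^{d}=\sum_{j=0}^{d}\beta ^{d}\cdot \tilde{D}_{j}+2\beta ^{d}\cdot F-\sum_{u}\left( m_{u}-1\right) \beta ^{d}\cdot q^{\ast }D_{u}.  \label{total}
\end{equation}
We estimate the three terms in turn.

For the first we count Fourier modes. Let $k$ be sufficiently divisible. A section of $kL$ on $D_{j}$ of weight $x$ has the form $f\chi ^{x}$. Here $x$ is a lattice point in the $j$-th facet of $ks\Delta $, and $f$ is a rational function on $\mathbb{P}^{1}$ which is regular on $U$. The toric description over $U_{i}$ says that the order of $f$ at $z_{i}$ is at least $-k\Psi _{i}\left( x/k\right) $. So the space of these sections is
\begin{equation*}
H^{0}\left( \mathbb{P}^{1},\mathcal{O}\left( \sum_{i}\left\lfloor k\Psi _{i}\left( x/k\right) \right\rfloor z_{i}\right) \right) ,
\end{equation*}
and by (\ref{small}) its dimension is at most $ks+1$. Since $rE$ is effective and does not contain $\tilde{D}_{j}$,
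\begin{equation*}
h^{0}\left( \tilde{D}_{j},k\beta \right) \leq h^{0}\left( D_{j},kL\right) \leq \left( ks+1\right) \binom{ks+d-1}{d-1}.
\end{equation*}
The class $\beta $ is nef, so the left side is $\left( \beta ^{d}\cdot \tilde{D}_{j}\right) k^{d}/d!+o\left( k^{d}\right) $. Hence
\begin{equation*}
\beta ^{d}\cdot \tilde{D}_{j}\leq d\,s^{d}.
\end{equation*}

For the second term, the general fiber of $\tilde{X}$ is $\mathbb{P}^{d}$ blown up at a point, so $\beta ^{d}\cdot F=s^{d}-r^{d}\leq s^{d}$.

For the third term, a component with $m_{u}\geq 2$ is disjoint from $S_{0}$, so $\beta ^{d}\cdot q^{\ast }D_{u}=L^{d}\cdot D_{u}$. By Proposition \ref{Fiber}(iii), each of the fibers over $z_{1},...,z_{N}$ contributes at least $s^{d}/4$ to the sum.

Putting these into (\ref{total}), we obtain
\begin{equation}
c_{1}\left( X\right) \cdot \alpha ^{d}\leq \left( d\left( d+1\right) +2-\frac{N}{4}\right) s^{d}=-s^{d}.  \label{final}
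\end{equation}
The number $s$ is the degree of $\alpha $ on a fixed curve in $X$, namely a general line in a general fiber of $\pi $. Since $X$ is rational, $H^{2,0}\left( X\right) =0$ and the ample rational classes are dense in the K\"{a}hler cone. So (\ref{final}) holds for every K\"{a}hler class, with $s>0$. We have proved the following theorem.

\begin{theorem}
\label{Main}For every $n\geq 3$ there is a smooth projective rational variety $X$ of dimension $n$ such that
\begin{equation*}
c_{1}\left( X\right) \cdot \alpha ^{n-1}<0
\end{equation*}
for every K\"{a}hler class $\alpha $ on $X$.
\end{theorem}

\begin{corollary}
\label{Curv}Every K\"{a}hler metric on $X$ has negative total scalar curvature. In particular its scalar curvature and its holomorphic sectional curvature are both negative somewhere.
\end{corollary}

Proof of corollary: The total scalar curvature of $\omega $ is a positive multiple of $c_{1}\left( X\right) \cdot \left[ \omega \right] ^{n-1}$. By Berger's formula \cite{Be}, the scalar curvature at a point is a positive multiple of the average of the holomorphic sectional curvatures there. $\square $

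\bigskip

Remark: On $X^{\prime }$ the class $L+kF$ is ample for large $k$, and
\begin{equation*}
c_{1}\left( X^{\prime }\right) \cdot \left( L+kF\right) ^{d}=kd\left( d+1\right) s^{d-1}+O\left( 1\right) >0.
\end{equation*}
When $n=3$, the section $S_{0}$ is a $\left( -1,-1\right) $-curve and $X$ is its Atiyah flop. So one flop can remove all K\"{a}hler classes of positive total scalar curvature.

\section{Toric manifolds without extremal metrics}

In this section we apply the same method to a compact polytope. We now have to control its boundary measure as well as its shape.

\bigskip

\textbf{Donaldson's functional}

Let $P$ be the moment polytope of a K\"{a}hler class on a compact toric manifold. There is a unique affine function $A_{P}$ such that
\begin{equation*}
\mathcal{L}_{P}\left( f\right) =\int_{\partial P}f\,d\sigma -\int_{P}A_{P}f\,dx
\end{equation*}
vanishes for all affine $f$. Suppose that the class contains an extremal metric. By Calabi's theorem \cite{Ca} we may assume that it is $T^{n}$-invariant. By Abreu's formula \cite{Ab}, the Legendre transform $\psi $ of its potential then satisfies $-\sum \partial _{j}\partial _{k}\psi ^{jk}=A_{P}$, where $\left( \psi ^{jk}\right) $ is the inverse of the Hessian. Donaldson's integration by parts \cite{Do} gives
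\begin{equation}
\mathcal{L}_{P}\left( f\right) =\int_{P}\sum \psi ^{jk}\,\partial _{j}\partial _{k}f\,dx\geq 0  \label{stable}
\end{equation}
for every smooth convex $f$. This condition is unchanged when $P$ is translated or rescaled.

\bigskip

\textbf{An unstable octahedron}

For $0<\varepsilon <1$ put $a_{+}=1$ and $a_{-}=-\varepsilon $. Let $O\subset \mathbb{R}^{3}$ be the octahedron with vertices $v_{i,\pm }=a_{\pm }e_{i}$. It is defined by the eight inequalities
\begin{equation*}
\ell _{\kappa }=1-\sum_{i=1}^{3}\frac{x_{i}}{a_{\kappa _{i}}}\geq 0,\qquad \kappa \in \left\{ +,-\right\} ^{3}.
\end{equation*}
Let $G$ be the facet with $\kappa =\kappa ^{\ast }=\left( -,+,+\right) $. No other facet is parallel to it, and the vertex $v_{2,-}$ does not lie on it.

Define an affine function $A$ by asking that $\int_{O}Af\,dx$ equal the integral of $f$ over $G$ for all affine $f$. Its sign does not depend on how area on $G$ is normalized. As $\varepsilon \rightarrow 0$, the octahedron tends to the standard simplex, $G$ tends to the face $x_{1}=0$, and $v_{2,-}$ tends to the origin. In the limit $A$ depends only on $x_{1}$, by symmetry. It has positive integral and is orthogonal to $x_{1}$. The means of $x_{1}$ and $x_{1}^{2}$ on the simplex are $1/4$ and $1/10$, so $A$ is a positive multiple of $2-5x_{1}$.

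We can therefore fix $\varepsilon $ so that $A\left( v_{2,-}\right) >0$. Choose a smooth convex $f_{0}\geq 0$ which is positive at $v_{2,-}$ and vanishes on $O$ outside a small neighborhood of this vertex. Then
\begin{equation}
f_{0}|_{G}=0,\qquad \int_{O}Af_{0}\,dx>0.  \label{unstable}
\end{equation}

\bigskip

\textbf{Marked pairs of facets}

Four facets pass through the vertex $v_{i,\pm }$, namely those with $\kappa _{i}=\pm $. The sign $\left[ \kappa \right] =\kappa _{1}\kappa _{2}\kappa _{3}$ divides them into two pairs of opposite facets. We \textit{mark} the pair with $\left[ \kappa \right] =-1$ if $i=1,2$, and the pair with $\left[ \kappa \right] =+1$ if $i=3$. Each facet belongs to at most two marked pairs. The next lemma plays the role of (\ref{chain}).

\begin{lemma}
\label{Rigid}Let $Q$ be a compact convex set on which $\ell _{\kappa }+b_{\kappa }\geq 0$ for all $\kappa $, where the $b_{\kappa }$ are constants. Suppose that for each vertex $v$ of $O$ there is a point $y_{v}\in Q$ at which $\ell _{\kappa }+b_{\kappa }=0$ for both members of the marked pair of $v$. Then $Q=x^{0}+tO$ for some $x^{0}$ and some $t\geq 0$.
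\end{lemma}

Proof of lemma: Since $\ell _{\kappa }$ is an affine function of $\kappa $, we have $\sum_{\kappa _{i}=\pm }\left[ \kappa \right] \ell _{\kappa }=0$. So for $v=v_{i,\pm }$,
\begin{equation*}
B_{i,\pm }:=\sum_{\kappa _{i}=\pm }\left[ \kappa \right] b_{\kappa }=\sum_{\kappa _{i}=\pm }\left[ \kappa \right] \left( \ell _{\kappa }+b_{\kappa }\right) \left( y_{v}\right) .
\end{equation*}
This is nonnegative for $i=1,2$ and nonpositive for $i=3$. But $B_{i,+}+B_{i,-}$ does not depend on $i$. Hence all six numbers vanish, and all four functions $\ell _{\kappa }+b_{\kappa }$ with $\kappa _{i}=\pm $ vanish at $y_{v}$.

The vanishing of the $B_{i,\pm }$ says that $b_{\kappa }$ is orthogonal to $\kappa _{1}\kappa _{2}\kappa _{3}$ and to each $\kappa _{j}\kappa _{k}$ with $j\neq k$. So it is an affine function of $\kappa $, and we can write
\begin{equation*}
\ell _{\kappa }+b_{\kappa }=t-\sum_{i}\frac{x_{i}-x_{i}^{0}}{a_{\kappa _{i}}}.
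\end{equation*}
Then $y_{v}=x^{0}+tv$, and the remaining inequalities at $y_{v}$ give $t\geq 0$. Thus $Q$ is contained in $x^{0}+tO$ and contains its vertices. $\square $

\bigskip

\textbf{Constructing the fans}

To apply Lemma \ref{Survive} we need the normals of each marked pair to generate a smooth cone. In $\mathbb{Z}^{3}$ this means that their cross product is primitive.

\begin{lemma}
\label{Primitive}Let $w_{1},w_{2},w_{3}\in \mathbb{Z}^{3}$ be primitive. Every nonempty open cone contains an integral vector $\nu $ such that all three $\nu \times w_{j}$ are primitive.
\end{lemma}

Proof of lemma: Choose an integral $b$ in the cone with all $b\times w_{j}\neq 0$. Let $Z$ be the product of $2$, $3$ and the other primes which divide one of these vectors. Three lines do not cover $\mathbb{F}_{p}^{3}$. So there is an integral $\nu _{0}$ such that no $\nu _{0}\times w_{j}$ is divisible by a prime factor of $Z$. We may also arrange that all $\det \left( \nu _{0},b,w_{j}\right) \neq 0$.

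Put $\nu =\nu _{0}+kb$ with $k$ a multiple of $Z$. A prime $p$ which divides $\nu \times w_{j}$ does not divide $Z$, and it divides $\det \left( \nu _{0},b,w_{j}\right) $. There are finitely many such primes. Each of them is at least $5$ and excludes at most three residues of $k$, since $b\times w_{j}\neq 0$ modulo $p$. By the Chinese remainder theorem there are arbitrarily large admissible $k$. $\square $

\bigskip

Choose a lattice in the dual of $\mathbb{R}^{3}$ which contains $\nu ^{\ast }=d\ell _{\kappa ^{\ast }}$ as a primitive vector, and contains no nonzero multiple of the other seven $d\ell _{\kappa }$. A generic lattice through $\nu ^{\ast }$ will do. We change coordinates so that the lattice is $\mathbb{Z}^{3}$ and $\nu ^{\ast }=\left( 0,0,1\right) $, and we write vectors as $w=\left( \bar{w},w_{3}\right) $. For each small $\delta >0$ we construct a fan in three steps.

First we open each vertex of $O$ into an edge. The facets are triangles, so we can prescribe the values of an affine function at the vertices of a facet. Perturb $\ell _{\kappa }$ by $O\left( \delta \right) $ so that its value at a vertex $v$ of its facet is $0$ if $\kappa $ is in the marked pair of $v$, and is $\delta $ otherwise. At $v$ the two marked functions now vanish and the other six are positive. So every marked pair meets along an edge of the perturbed polytope, and this is an open condition. After a linear change of coordinates close to the identity, we may assume that the normal for $\kappa ^{\ast }$ is still $\nu ^{\ast }$.

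Second we make the normals integral. Using Lemma \ref{Primitive}, perturb the other seven functions one at a time, by less than $\delta $ and so little that the marked edges remain. We arrange that each primitive normal generates a smooth cone with $\nu ^{\ast }$, and with each normal already chosen with which it forms a marked pair. We also adjust the constant terms so that the polytope is rational and simple. Call the resulting functions $\ell _{\kappa }^{\delta }$, and let $G_{\delta }$ be the facet with normal $\nu ^{\ast }$.

Third we protect $G_{\delta }$ from the resolution. Let $\nu ^{\ast },u,u^{\prime }$ be the normals at a vertex of $G_{\delta }$. The vectors $\bar{u},\bar{u}^{\prime }\in \mathbb{Z}^{2}$ are primitive. Insert primitive vectors $\bar{w}$ between them so that any two consecutive vectors form a basis. Lift each $\bar{w}$ to the lattice vector $w$ in the interior of $\mathrm{cone}\left( \nu ^{\ast },u,u^{\prime }\right) $ with the smallest $w_{3}$. Cut off the vertex by planes with these normals, in such a way that each plane contributes an edge to $G_{\delta }$. The cuts can be made arbitrarily close to the vertex, so the marked edges remain. When this has been done at every vertex of $G_{\delta }$, all cones containing $\nu ^{\ast }$ are smooth.

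Moreover, there is a constant $C$ independent of $\delta $ such that
\begin{equation}
\left| w_{3}\right| \leq C\left| \bar{w}\right| \quad \text{for every normal }w\text{ adjacent to }\nu ^{\ast }.  \label{angle}
\end{equation}
For $u$ and $u^{\prime }$ this holds because no other facet of $O$ is parallel to $G$. It follows for the inserted vectors because the angle between $\bar{u}$ and $\bar{u}^{\prime }$ stays away from $\pi $. Indeed, before the cuts $G_{\delta }$ is bounded and contains a disk of fixed radius.

Let $X_{\delta }$ be the smooth projective toric threefold obtained from this polytope by Lemma \ref{Survive}. Its fan contains the six marked cones. The cones containing $\nu ^{\ast }$ are unchanged, so (\ref{angle}) still holds.

\bigskip

\textbf{All K\"{a}hler classes look alike}

\begin{proposition}
\label{Limit}Let $\delta _{k}\rightarrow 0$, and let $P_{k}$ be the moment polytope of any K\"{a}hler class on $X_{\delta _{k}}$. After passing to a subsequence, translating and rescaling, $P_{k}$ converges to $O$ and its boundary measure converges weakly to the area measure of $G$.
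\end{proposition}

Proof of proposition: Normalize $P_{k}$ to contain the origin and have diameter one, and pass to a Hausdorff limit $Q$. Eight of the facets of $P_{k}$ are given by $\ell _{\kappa }^{\delta _{k}}+b_{\kappa }^{k}\geq 0$. The constants are bounded, because each of these functions vanishes somewhere on $P_{k}$. By Lemma \ref{Survive}, each marked pair vanishes at a common point of $P_{k}$. Along a subsequence the constants and the points converge, and Lemma \ref{Rigid} applies to $Q$. Since $Q$ has diameter one, we can change the normalization so that $Q=O$.

Let $G_{k}$ be the facet of $P_{k}$ with normal $\nu ^{\ast }$. Every limit of points of $G_{k}$ lies in $G$. Conversely, let $x$ be in the relative interior of $G$, and let $x_{k}$ be its vertical projection to the plane of $G_{k}$. There is $\varrho >0$ such that, for any small $t>0$ and all large $k$, $P_{k}$ contains the horizontal disk of radius $\varrho $ centered at height $t$ above $x_{k}$. The defining function of an adjacent facet with normal $w$ is nonnegative on this disk. So its value at $x_{k}$ is at least $\varrho \left| \bar{w}\right| -t\left| w_{3}\right| $, which by (\ref{angle}) is positive when $t<\varrho /C$. Thus $x_{k}\in G_{k}$ for large $k$, and $G_{k}\rightarrow G$.

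It remains to show that the other facets carry no measure in the limit. Fix $M>0$. The total Euclidean area of $\partial P_{k}$ is bounded, so the facets with $\left| \nu \right| >M$ have total $\sigma $-measure $O\left( 1/M\right) $. There are finitely many primitive $\nu \neq \nu ^{\ast }$ with $\left| \nu \right| \leq M$. By our choice of lattice none of them is normal to a facet of $O$. So a facet of $P_{k}$ with such a normal accumulates on an edge or a vertex of $O$, and its area tends to zero. Now let $M\rightarrow \infty $. $\square $

\begin{theorem}
\label{Extremal}For every $n\geq 3$ there is a smooth projective toric variety of dimension $n$ such that (\ref{stable}) fails in each of its K\"{a}hler classes. In particular it has no extremal K\"{a}hler metric.
\end{theorem}

Proof of theorem: For $n=3$ we claim that $X_{\delta }$ has this property when $\delta $ is small. Otherwise there is a sequence $P_{k}$ as in Proposition \ref{Limit} for which (\ref{stable}) holds. The function $A_{P_{k}}$ is determined by the moments of order at most two of $P_{k}$ and of order at most one of its boundary measure. So it converges to a positive multiple $cA$ of $A$. By (\ref{unstable}),
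\begin{equation*}
\mathcal{L}_{P_{k}}\left( f_{0}\right) \rightarrow -c\int_{O}Af_{0}\,dx<0,
\end{equation*}
which is a contradiction.

For $n>3$ take $X_{\delta }\times \mathbb{P}^{n-3}$. Each of its moment polytopes is a product $P\times P^{\prime }$, and $A_{P\times P^{\prime }}=A_{P}+A_{P^{\prime }}$. For a function $f$ pulled back from $P$ we have $\mathcal{L}_{P\times P^{\prime }}\left( f\right) =\mathrm{vol}\left( P^{\prime }\right) \mathcal{L}_{P}\left( f\right) $. So (\ref{stable}) fails again. $\square $

\bigskip

Remark: By \cite{Br} and \cite{WZ}, the bound $n\geq 3$ is sharp in Theorem \ref{Main} and in Theorem \ref{Extremal}. We have made no attempt to keep the Picard numbers of the examples small.

\begin{thebibliography}{BCT}

\bibitem[Ab]{Ab} M. Abreu, \textit{K\"{a}hler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998).

\bibitem[Be]{Be} M. Berger, \textit{Sur les vari\'{e}t\'{e}s d'Einstein compactes}, Comptes Rendus de la IIIe R\'{e}union du Groupement des Math\'{e}maticiens d'Expression Latine, 1966.

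\bibitem[BCT]{BCT} C. Boyer, D. Calderbank and C. T\o nnesen-Friedman, \textit{The K\"{a}hler geometry of Bott manifolds}, Adv. Math. 350 (2019).

\bibitem[Br]{Br} G. Brown, \textit{The sign of scalar curvature on K\"{a}hler blowups}, preprint, 2024.

\bibitem[Ca]{Ca} E. Calabi, \textit{Extremal K\"{a}hler metrics II}, in Differential Geometry and Complex Analysis, Springer, 1985.

\bibitem[CRS]{CRS} I. Chiose, R. R\u{a}sdeaconu and I. \c{S}uvaina, \textit{Balanced metrics on uniruled manifolds}, Comm. Anal. Geom. 27 (2019).

\bibitem[CLS]{CLS} D. Cox, J. Little and H. Schenck, \textit{Toric Varieties}, Amer. Math. Soc., 2011.

\bibitem[Do]{Do} S. K. Donaldson, \textit{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).

\bibitem[FN]{FN} A. Fujiki and S. Nakano, \textit{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. 7 (1971/72).

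\bibitem[FP]{FP} O. Fujino and S. Payne, \textit{Smooth complete toric threefolds with no nontrivial nef line bundles}, Proc. Japan Acad. Ser. A 81 (2005).

\bibitem[FS]{FS} O. Fujino and H. Sato, \textit{Smooth projective toric varieties whose nontrivial nef line bundles are big}, Proc. Japan Acad. Ser. A 85 (2009).

\bibitem[Gu]{Gu} V. Guillemin, \textit{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994).

\bibitem[HW]{HW} G. Heier and B. Wong, \textit{Scalar curvature and uniruledness on projective manifolds}, Comm. Anal. Geom. 20 (2012).

\bibitem[Hi]{Hi} N. Hitchin, \textit{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. 27, Part 2, 1975.

\bibitem[HSY]{HSY} D. Hwang, H. Sato and N. Yotsutani, \textit{Toric Fano manifolds that do not admit extremal K\"{a}hler metrics}, preprint, 2024.

\bibitem[IS]{IS} N. Ilten and H. S\"{u}ss, \textit{Polarized complexity-1 $T$-varieties}, Michigan Math. J. 60 (2011).

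\bibitem[KM]{KM} J. Koll\'{a}r and S. Mori, \textit{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem[Le]{Le} N. C. Leung, \textit{Mirror symmetry without corrections}, Comm. Anal. Geom. 13 (2005).

\bibitem[Lv]{Lv} M. Levine, \textit{A remark on extremal K\"{a}hler metrics}, J. Differential Geom. 21 (1985).

\bibitem[Od]{Od} T. Oda, \textit{Convex Bodies and Algebraic Geometry}, Springer, 1988.

\bibitem[Sh]{Sh} Z. Sha, \textit{A variational characterization of positive scalar curvature K\"{a}hler metrics}, arXiv:2608.20023.

\bibitem[WZ]{WZ} X.-J. Wang and B. Zhou, \textit{On the existence and nonexistence of extremal metrics on toric K\"{a}hler surfaces}, Adv. Math. 226 (2011).

\bibitem[Ya1]{Ya1} X. Yang, \textit{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018).

\bibitem[Ya2]{Ya2} X. Yang, \textit{Scalar curvature on compact complex manifolds}, Trans. Amer. Math. Soc. 371 (2019).

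\bibitem[Y1]{Y1} S.-T. Yau, \textit{On the curvature of compact Hermitian manifolds}, Invent. Math. 25 (1974).

\bibitem[Y2]{Y2} S.-T. Yau, \textit{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Studies 102, 1982.

\end{thebibliography}

\end{document}
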